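\documentclass[12pt,reqno]{amsart}
\numberwithin{equation}{section}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}

\newcommand\CC{\mathbb{C}}
\newcommand\RR{\mathbb{R}}
\newcommand\PP{\mathbb{P}}
\newcommand\cO{{\mathscr O}}
\newcommand\cE{{\mathscr E}}
\newcommand\cJ{{\mathscr J}}
\newcommand\cM{{\mathscr M}}
\newcommand\cW{{\mathscr W}}
\newcommand\fg{\mathfrak{g}}
\newcommand\del{\partial}
\newcommand\minus{\smallsetminus}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\ev}{ev}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\theoremstyle{definition}
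\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Abundance for irregularity divisors]{Abundance for the irregularity divisor of a holonomic system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The irregularity divisor of a holonomic system measures how far its solutions are from the Nilsson class. We prove that this divisor is abundant, meaning that its Iitaka dimension equals its numerical dimension, whenever the differential Galois group has perfect Lie algebra. The same holds for every holonomic ideal in the Weyl algebra whose Galois group is connected, or has irreducible identity component. For such systems the irregularity along a curve is a height function attached to an algebraic fibration, and the solutions are of Nilsson class along the fibers. When the group is simple, the leading terms of the exponential factors determine the exact number of variables on which the system depends. If this number is at least two, the system is determined by its formal completion along the irregularity divisor.
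\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

At an irregular singular point, the formal solutions of a linear ordinary differential equation are Nilsson series multiplied by exponential factors. In several variables, the canonical series algorithm of Saito, Sturmfels and Takayama~\cite{SST} finds Nilsson series, and these form a basis when the system is regular. Dickenstein, Mart\'{\i}nez and Matusevich~\cite{DMM} studied what happens for irregular $A$-hypergeometric systems with $A$ pointed. Some weight vectors still give a basis of convergent Nilsson series, while others give too few series.

For an arbitrary holonomic system, the missing formal solutions are supplied, after blowing up, by the theorem of Kedlaya~\cite{Ke2} and Mochizuki~\cite{Mo} on the resolution of turning points. The poles of their exponential factors form a divisor, whose global geometry is the subject of this article.

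\begin{definition}
\label{def:intro}
Let $K$ be the function field of a complex variety. A \textbf{differential module} over $K$ is a finite dimensional $K$-vector space $M$ with an integrable connection. Let $X$ be a smooth projective model on which $M$ has no turning points. The \textbf{irregularity divisor} $\Irr(M)$ is the effective divisor on $X$ whose coefficient along a prime divisor is the irregularity of $M$ on a general transversal curve. It is \textbf{abundant} if its Iitaka dimension $\kappa(M)$ equals its numerical dimension $\nu(M)$.
\end{definition}

A holonomic ideal $J$ in the Weyl algebra $D_n$ gives the module $\CC(x)\otimes_{\CC[x]} D_n/J$, whose dimension is the holonomic rank of $J$. Kedlaya~\cite{Ke3} showed that $\Irr(M)$ defines a relatively nef Cartier b-divisor, and Hu and Teyssier~\cite{HT} used it to bound de Rham cohomology on surfaces.

The two dimensions in Definition~\ref{def:intro} carry different kinds of information. The number $\nu(M)$ is read from the leading terms of the exponential factors. The number $\kappa(M)$ counts algebraically independent rational functions with poles on $\Irr(M)$. An exponential factor is defined only locally, and only up to a holomorphic function, so there is no evident source of such rational functions. Indeed, a module of rank one can have $\nu=1$ and $\kappa=0$ (Example~\ref{ex:serre}).

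Our main result, Theorem~\ref{thm:abundance}, says that this failure is caused only by the abelian part of the differential Galois group $G$. We prove that
\[
\kappa(M)=\nu(M)
\]
if the Lie algebra of $G$ is perfect. We also prove it for every holonomic ideal such that $G$ is connected or $G^\circ$ acts irreducibly. In these cases there is, after a finite extension of $K$, a fibration $f\colon X\to Y$ with $\dim Y=\nu(M)$ such that $M$ is regular on the general fiber. Moreover, the total irregularity of $M$ on a curve $C$ lies between two positive multiples of the degree of $f_*C$, for all $C$ outside a fixed hypersurface (Corollary~\ref{cor:height}).

More is true when the derived algebra of $G$ is simple, $G^\circ$ acts irreducibly and $\End M$ is irregular. Then $\nu(\End M)$ is exactly the number of variables on which $\End M$ depends (Theorem~\ref{thm:simple}). If this number is at least two, $M$ is determined by its formal completion along the irregularity divisor (Corollary~\ref{cor:formal}). In one variable this is false, because Stokes matrices can vary while the formal solutions stay the same up to isomorphism.

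The closest earlier result is due to Loray, Pereira and Touzet~\cite[Theorem~E]{LPT}. They proved that an irregular $\mathfrak{sl}_2$-connection either is virtually solvable or comes projectively from a curve. This is the case of rank two, where $\nu\leq1$. Their proof uses a criterion of Neeman~\cite{Ne} for a divisor to be a fiber, and Lemma~\ref{lem:dichotomy} below adapts the dichotomy in Neeman's argument. Rigidity phenomena for Stokes data in higher dimension were found by Teyssier~\cite{Te}.

The idea of building fibrations from spectral one-forms comes from the work of Simpson~\cite{Si2}, Katzarkov~\cite{Kt}, Zuo~\cite{Zu} and Eyssidieux~\cite{Ey} on local systems. Our analytic input is Mochizuki's theory of wild harmonic bundles~\cite{Mo}; he has recently used their spectral covers to study connections of bounded irregularity~\cite{Mo2}. To relate these covers to numerical dimension we use Baker--Akhiezer functions, in the sense of Krichever~\cite{Kr} and Nakayashiki~\cite{Na}.

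The article is arranged as follows. Section~\ref{sec:polar} turns the exponential factors into global objects, called polar parts. Section~\ref{sec:numerical} computes the numerical dimension of a space of polar parts that admits no auxiliary fibration (Theorem~\ref{thm:dimV}). Section~\ref{sec:psh} deduces a Liouville theorem for plurisubharmonic functions (Theorem~\ref{thm:liouville}). Neither of these two sections involves differential equations. In Section~\ref{sec:simple} we apply the Liouville theorem to the norm of the spectral projections of a Higgs field. Abundance is proved in Section~\ref{sec:abundance}, and Section~\ref{sec:formal} treats formal solutions.

\section{Polar parts and the irregularity divisor}
\label{sec:polar}

In this section we fix notation, state the results that we need from~\cite{Ke2,Mo}, and label the exponential factors consistently along the whole boundary.

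\begin{convention}
\label{conv}
Throughout, $X$ is a smooth complex projective variety of dimension $n$, and $H$ is an ample divisor. For $I$ nef, $\nu(I)$ is the largest $j$ with $I^jH^{n-j}>0$. For effective divisors we write $I\asymp I'$ if $c^{-1}I\leq I'\leq cI$ for some $c>0$.

A \textbf{fibration} is a surjective morphism of normal projective varieties with connected fibers. A very general fiber of a fibration $X\to Y$ is isomorphic to the geometric generic fiber through a field isomorphism $\CC\cong\overline{\CC(Y)}$, compatibly with any given finite collection of algebraic data. We use this to transfer algebraic statements from one to the other.
\end{convention}

The invariants $\kappa$ and $\nu$ do not change under pullback by surjective morphisms. Nef effective divisors with $I\asymp I'$ have the same $\kappa$ and the same $\nu$. We use the Hodge index theorem in the following form.

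\begin{lemma}
\label{lem:hodge}
Let $N_1,\dots,N_{n-2}$ be nef divisors, and let $q(x,y)=x\,y\,N_1\cdots N_{n-2}$ on $H^{1,1}(X,\RR)$. Suppose that $q(x,y)=0$.
\begin{enumerate}[1.]
\item If $q(x,x)>0$, then $q(y,y)\leq 0$, with equality only if $y\in\rad q$.
\item If $q(x,x)=0$ and $x\notin\rad q$, then $q(y,y)\leq0$, with equality only if $y\in\RR x+\rad q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both parts hold for any form with at most one positive eigenvalue. If the $N_i$ are ample, $q$ has this property by restriction to a complete intersection surface. The property passes to limits.
\end{proof}

\subsection{Polar parts}
Let $\cM$ be the sheaf of meromorphic functions on $X$, and let $\widetilde X$ be the universal cover.

\begin{definition}
A \textbf{polar part} is a global section of $\cM/\cO$. If $V$ is a finite dimensional space of polar parts, $\cJ_V$ is the fractional ideal generated by $1$ and by local representatives of the elements of $V$. We say that $V$ is \textbf{resolved} if $\cJ_V$ is invertible, and then we write $\cJ_V=\cO(I_V)$. For $V=\CC\alpha$ we write $I_\alpha$.
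\end{definition}

Every $V$ becomes resolved after blowing up. The divisor $I_V$ is effective, and it is compatible with pullback by morphisms whose image is not contained in it.

A polar part $\alpha$ has an obstruction class in $H^1(X,\cO)$, and antiholomorphic one-forms map isomorphically onto this group. Hence there is a unique holomorphic one-form $\omega_\alpha$ such that $\alpha$ is the polar part of a meromorphic function $g_\alpha$ on $\widetilde X$ with
\begin{equation}
\label{eq:periods}
g_\alpha(\gamma x)=g_\alpha(x)+\int_\gamma\overline{\omega}_\alpha ,\qquad \gamma\in\pi_1(X).
\end{equation}
The form $\omega_\alpha$ vanishes if and only if $\alpha$ is the polar part of a rational function. We write $\Omega_\alpha$ for the nef class of $\sqrt{-1}\,\omega_\alpha\wedge\overline\omega_\alpha$.

\begin{lemma}
\label{lem:polar}
Let $V$ be resolved and let $I=I_V\neq0$.
\begin{enumerate}[1.]
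\item The divisor $I$ is nef, and $\nu(I)\leq\dim V$.
\item The leading terms of the elements of $V$ define a morphism $\lambda\colon\Supp I\to\PP(V^*)$ with $\lambda^*\cO(1)=\cO(I)|_{\Supp I}$. We have $\nu(I)=1+\dim\lambda(\Supp I)$.
\item Suppose that a subvariety $Z$ avoids the poles of all elements of a subspace $V_0\subset V$. Put $e=\dim V/V_0$. Then $I^{e+1}\cdot Z$ is numerically trivial, and so is $\Omega_\alpha\cdot Z$ for $\alpha\in V_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cE_V$ be the sheaf of pairs $(u,v)\in\cM\times(V\otimes\cO)$ such that $v$ is the polar part of $u$. It is an extension of $V\otimes\cO$ by $\cO$, and it surjects onto $\cJ_V$. So $I$ is nef.

If a bundle of rank $k$ with trivial Chern classes has a line bundle quotient $L$, the kernel has rank $k-1$ and Chern class $(1+L)^{-1}$. Hence $L^k=0$. Applied to $\cE_V$, this gives $\nu(I)\leq \dim V$. Applied to $\cE_{V_1}|_Z$, where $V_1$ is a complement of $V_0$, it gives the first claim of part~3. On a resolution of $Z$, the form $dg_\alpha$ is holomorphic and cohomologous to $\overline\omega_\alpha$, so both vanish. This gives the second claim.

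Finally, the elements of $V$ are global sections of $\cO(I)/\cO$ that generate it, which defines $\lambda$. The number $I^{j+1}H^{n-j-1}$ is positive exactly when some component of $I$ has an image of dimension at least $j$.
\end{proof}

\subsection{Good models}
Let $M$ be a differential module of rank $r$ over $K$. Let $\CC(X)$ be a finite extension of $K$, and let $D\subset X$ be a simple normal crossing divisor outside which $M$ is a flat bundle.

The pair $(X,D)$ is an \emph{unramified good model} for $M$ if the following holds at each $P\in D$. The completion of $M$ at $P$ is a direct sum of modules $e^{a}\otimes R_a$, where $R_a$ is regular and $a\in\cO_P(*D)/\cO_P$. Each nonzero $a$, and each nonzero difference $a-b$, is a unit divided by a monomial in the equations of $D$. The polar divisors of the differences are totally ordered.

The $a$ are the \emph{irregular values} of $M$, and the rank of $R_a$ is the multiplicity of $a$. A \emph{good model}, or a model without turning points, is one for which this holds after local covers ramified along $D$.

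Good models with $\CC(X)=K$ exist, by~\cite{Ke2} and \cite[Chapter~16]{Mo}. A Kawamata cover makes them unramified. Goodness persists under pullback, and irregular values pull back. On an unramified good model, $\Irr(M)$ is locally the sum of the polar divisors of the irregular values, with multiplicity. It is therefore compatible with pullback, and it depends only on the semisimplification of $M$.

Recall that a pluriharmonic metric $h$ on a flat bundle writes the connection as $\bar\del+\del+\theta+\theta^\dagger$, where $\bar\del+\del$ is unitary and $(E,\bar\del,\theta)$ is a Higgs bundle~\cite{Si1}.

\begin{theorem}[{Mochizuki \cite[Chapter~16, Sections~7.2 and~7.4]{Mo}}]
\label{thm:mochizuki}
Let $M$ be semisimple, with unramified good model $(X,D)$. Then $M$ has a pluriharmonic metric $h$ on $X\minus D$ with the following properties.
\begin{enumerate}[1.]
\item Near each $P\in D$ we have $(E,\theta)=\bigoplus_a(E_a,\theta_a)$, where $a$ runs through the irregular values and the rank of $E_a$ is the multiplicity of $a$. For each logarithmic vector field $\xi$, the characteristic polynomial of $(\theta_a-\frac12da)(\xi)$ is holomorphic at $P$.
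\item The projections onto the $E_a$, and the endomorphisms $(\theta_a-\frac12da)(\xi)$, are bounded near $P$ with respect to $h$.
\item In a rational frame of $M$, both $h$ and $h^{-1}$ have polynomial growth.
\end{enumerate}
\end{theorem}

These properties persist under pullback to any unramified good model that dominates $(X,D)$.

\begin{proposition}
\label{prop:global}
Let $M$ be semisimple. On a suitable unramified good model, there are rational one-forms $\eta_1,\dots,\eta_r$ and resolved polar parts $\varphi_1,\dots,\varphi_r$ with the following properties. The $\eta_i$ are the eigenvalues of $\theta$, the $\varphi_i$ are the irregular values of $M$ at every point, and $\eta_i-\frac12d\varphi_i$ is everywhere locally a logarithmic form.
\end{proposition}

\begin{proof}
The coefficients of $\det(T-\theta)$ are meromorphic along $D$, hence rational. The components of $\theta$ commute, so this polynomial is a product of factors $T-\eta_i$ over a finite extension of $\CC(X)$. Pass to a good model of that extension.

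Near $P\in D$, the form $\eta_i$ is an eigenvalue of some $\theta_a$. Then $(\eta_i-\frac12da)(\xi)$ is meromorphic and bounded, so it is holomorphic. Now $da$ is logarithmic only when $a$ is holomorphic. Thus $a$ is determined by $\eta_i$, and these germs glue to a polar part $\varphi_i$. It is resolved because the model is good.
\end{proof}

In particular $\Irr(M)=\sum_i I_{\varphi_i}$ is nef. By semisimplification, $\Irr(M)$ is nef for every $M$ and on every good model, so $\kappa(M)$ and $\nu(M)$ are well defined.

\section{The numerical dimension of a space of polar parts}
\label{sec:numerical}

The inequality $\nu(I_V)\leq\dim V$ is often strict, as the polar parts of $x$ and $x^2$ show. Our goal here is to prove that it is an equality unless there is a fibration that simplifies $V$. In this section $V$ is resolved, $I=I_V$, and $\nu=\nu(I)$ satisfies $1\leq\nu<n$. We put
\begin{equation}
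\label{eq:q}
q(x,y)=x\,y\,I^{\nu-1}H^{n-\nu-1},
\end{equation}
so that $q(I,I)=0$ and $q(I,H)>0$.

\begin{definition}
The space $V$ is \textbf{primitive} if $q(\Omega_\alpha,I)>0$ for every nonzero $\alpha\in V$.
\end{definition}

This does not depend on $H$. It persists under blowing up, by the projection formula.

\begin{lemma}
\label{lem:dichotomy}
If $V$ is not primitive, then after blowing up there is a fibration $X\to Y$ with $\dim Y\geq1$ whose general fiber $F$ satisfies $\dim Y+\nu(I|_F)\leq\nu$.
\end{lemma}

\begin{proof}
Let $\alpha\neq0$ satisfy $q(\Omega_\alpha,I)=0$. We first find a nonconstant morphism such that the pullback $A$ of an ample divisor satisfies $q(A,I)=0$.

If $\omega_\alpha=0$, then $\alpha$ is the polar part of a rational function, which becomes a morphism to $\PP^1$ after blowing up. Take $A=I_\alpha$. Since $A\leq I$, we have $q(A,I)=0$.

If $\omega_\alpha\neq0$, use part~2 of Lemma~\ref{lem:polar} to represent a multiple of $I^\nu H^{n-\nu-1}$ by an effective one-cycle. The form $\omega_\alpha$ vanishes on its components, so they generate a proper abelian subvariety of the Albanese variety. The map from $X$ to the quotient is nonconstant and contracts the cycle.

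Let $X\to Y$ be the Stein factorization of this morphism. Put $d=\dim Y$ and $k=\nu(I|_F)$. Then $A^dI^kH^{n-d-k}>0$ and $I^\nu H^{n-\nu}>0$. The exponent vectors of the nonzero intersection numbers of nef divisors form an M-convex set \cite[Theorems~2.25 and~4.6]{BH}. This means that if $u$ and $v$ belong to the set and $u_i>v_i$, then so does $u-e_i+e_j$ for some $j$ with $u_j<v_j$.

If $d+k>\nu$, apply this to $u=(0,\nu,n-\nu)$ and $v=(d,k,n-d-k)$, with $i=3$. We get $q(A,I)>0$ or $q(I,I)>0$, and both are false.
\end{proof}

Choose the $g_\alpha$ linearly in $\alpha$. They form a meromorphic map $g\colon\widetilde X\dashrightarrow V^*$ with $g\circ\gamma=g+p(\gamma)$, where $p(\gamma)\in V^*$ is given by~\eqref{eq:periods}.

Let $W$ be a finite dimensional space of polynomials on $V^*$ that is stable under all directional derivatives $\del_p$. The functions $Q(g)$, for $Q\in W$, generate a fractional ideal that descends to $X$. We call it $\cJ(W)$. It is a quotient of the flat bundle $\cW$ associated to the action of $\pi_1(X)$ on $W$ by translations. This action is unipotent, so $\cW$ is an iterated extension of trivial line bundles.

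Fix a component $Z_0$ of $I$ with $\dim\lambda(Z_0)=\nu-1$.

\begin{lemma}
\label{lem:key}
Suppose that $V$ is primitive, and let $P$ be a nonconstant polynomial on $V^*$. Let $W$ be spanned by $P$ and all its derivatives, and let $W'=\sum_p\del_pW$. Then $\cJ(W')\neq\cJ(W)$ at the general point of $Z_0$.
\end{lemma}

\begin{proof}
After blowing up, we may assume that $I=\sum i_aZ_a$ has simple normal crossing support and that $\cJ(W)=\cO(N)$. The divisor $N$ is nef, and $0\leq N\leq(\deg P)I$. So $q(N,I)=0$. The numbers $q(N,Z_a)$ and $q(I,Z_a)$ are nonnegative, and therefore they all vanish.

\emph{Step 1: a connected fiber that carries all periods.} Let $\Supp I\to T$ be the Stein factorization of $\lambda$. The image $T_0$ of $Z_0$ is an irreducible component of $T$, because $\dim T=\nu-1$. Let $I'$ be the part of $I$ supported on the components that map onto $T_0$.

The fiber $F$ over a general point of $T_0$ is connected. It is the union of the sets $F_a=F\cap Z_a$, for $Z_a$ in $I'$, and these are smooth of pure dimension $n-\nu\geq1$. For every class $x$,
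\begin{equation}
\label{eq:fiber}
q(x,Z_a)=e\,(x\cdot F_a\cdot H^{n-\nu-1}),
\end{equation}
where $e>0$ is the degree of $T_0$.

A component of $I'$ and a component of $I-I'$ meet over a proper closed subset of $T_0$. Hence $q(I',I-I')=0$. Since $q(I',I)=0$, we get $q(I',I')=0$. By Lemma~\ref{lem:hodge}, $I'\in cI+\rad q$, and $c>0$ because $q(I',H)>0$.

It follows that $q(\Omega_\alpha,I')>0$ for all $\alpha\neq0$. By~\eqref{eq:fiber}, each such $\omega_\alpha$ is nonzero on some $F_a$. Therefore the periods $p(\gamma)$ of the loops in the various $F_a$ span $V^*$.

\emph{Step 2: leading terms along one piece of the fiber.} Let $F'$ be a connected component of some $F_a$, and let $\Pi\subset V^*$ be the span of its periods. The line bundle $\cO(N)|_{F'}$ is a quotient of $\cW|_{F'}$, so it has a nonzero section. It has degree zero by~\eqref{eq:fiber}, so it is trivial.

Fix a trivialization, and let $\widetilde F'$ be a connected component of the preimage of $F'$ in $\widetilde X$. For $Q\in W$, the section $Q(g)$ of $\cO(N)$ restricts to a holomorphic function $\ell(Q)$ on $\widetilde F'$. We claim that
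\begin{equation}
\label{eq:claim}
\ell(Q)\text{ is constant, and }\ell(\del_pQ)=0\text{ for all }p\in\Pi.
\end{equation}

We use induction on $\deg Q$. If $Q$ is constant, then $\ell(Q)$ descends to the compact variety $F'$, and the claim is clear. In general, let $\gamma$ be a loop in $F'$ and let $p=p(\gamma)$. Taylor's formula gives
\[
Q(\,\cdot+p)-Q=\del_pQ+\del_pQ_1,\qquad Q_1\in W,\quad \deg Q_1<\deg Q .
\]
By induction, $\ell(Q)\circ\gamma-\ell(Q)$ equals the constant $\ell(\del_{p(\gamma)}Q)$. Thus $d\ell(Q)$ is a holomorphic form on $F'$ whose periods depend linearly on $p(\gamma)$. They are therefore the periods of $\overline\omega_\beta$ for some $\beta\in V$. A holomorphic form that is cohomologous to an antiholomorphic one is zero. This proves~\eqref{eq:claim}.

\emph{Step 3: conclusion.} For $x\in\widetilde X$, let $W_x\subset W$ be the hyperplane of those $Q$ for which $Q(g)$ vanishes at $x$ as a section of $\cO(N)$. By Step~2, $W_x$ is locally constant on the preimage of $F$. Each connected component of this preimage maps onto $F$, so it contains some $\widetilde F'$ for every $F'$. Hence $W_x$ contains $\del_pW$ for all the periods $p$ of Step~1. These span $V^*$, so $W'\subset W_x$. The fibers $F$ cover a dense subset of $Z_0$, and thus $\cJ(W')\subset\cO(N-Z_0)$.
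\end{proof}

\begin{theorem}
\label{thm:dimV}
If $V$ is primitive, then $\dim V=\nu$.
\end{theorem}

\begin{proof}
Take $H$ very ample with $H-K_X$ ample. By Kodaira vanishing, $H^1(X,\cO(H))=0$. By Kodaira vanishing and the Riemann--Roch theorem,
\begin{equation}
\label{eq:growth}
h^0(X,\cO(H+mI))=O(m^\nu).
\end{equation}
Choose a section $\sigma$ of $\cO(H)$ that does not vanish identically on $Z_0$.

Fix a basis of $V$, and let $k=(k_1,k_2,\dots)$ be formal coordinates on $V$. The characters $\gamma\mapsto e^{-\langle k,p(\gamma)\rangle}$ define a formal deformation of the line bundle $\cO(H)$. Since $H^1(X,\cO(H))=0$, the section $\sigma$ extends to all orders. In other words, there are holomorphic sections $\sigma_\mu$ of $\cO(H)$ on $\widetilde X$, with $\sigma_0=\sigma$, such that the Baker--Akhiezer function
\[
\Psi=e^{\langle k,g\rangle}\sum_\mu\sigma_\mu k^\mu
\]
is invariant under $\pi_1(X)$. For a polynomial $P$ on $V^*$ of degree at most $m$, put
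\[
\sigma_P=P(\del/\del k)\Psi\big|_{k=0}=P(g)\,\sigma+\sum_{\mu\neq0}(\del^\mu P)(g)\,\sigma_\mu .
\]
This is a global section of $\cO(H+mI)$, and it depends linearly on $P$.

If $P$ is a nonzero constant, then $\sigma_P\neq0$. If $P$ is nonconstant and $\sigma_P=0$, then $P(g)\in\cJ(W')$ at the general point of $Z_0$, contrary to Lemma~\ref{lem:key}. So $P\mapsto\sigma_P$ is injective. Now~\eqref{eq:growth} gives $\dim V\leq\nu$, and Lemma~\ref{lem:polar} gives the reverse inequality.
\end{proof}

\section{Plurisubharmonic functions with logarithmic growth}
\label{sec:psh}

We now show that divisors which avoid the poles of a polar part carry very little positivity. The outcome is a Liouville theorem along the fibers of a fibration whose base has dimension at most $\nu(I_V)$.

\begin{proposition}
\label{prop:negative}
Let $V$ be primitive, with $I$ and $\nu$ as in Section~\ref{sec:numerical}. Let $\Theta$ be an effective real divisor, each of whose components avoids the poles of some nonzero element of $V$. Suppose that the class of $\Theta$ contains a closed positive current with zero generic Lelong number along every prime divisor. Then $\Theta=0$.
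\end{proposition}

\begin{proof}
The hypothesis on the current implies that $\Theta$ restricts to a pseudoeffective class on every prime divisor \cite[Propositions~2.4 and~3.2]{Bo}. Therefore
\begin{equation}
\label{eq:movable}
\Theta^2N_1\cdots N_{n-2}\geq0\quad\text{for all nef }N_1,\dots,N_{n-2}.
\end{equation}
Assign to each component a line $L=\CC\alpha\subset V$ whose poles it avoids, and write $\Theta=\sum_L\Theta_L$ accordingly. Let $q$ be the form~\eqref{eq:q}. By Theorem~\ref{thm:dimV}, $\dim V=\nu$.

Apply part~3 of Lemma~\ref{lem:polar} in two ways. With $V_0=L=\CC\alpha$, it gives $q(I+\Omega_\alpha,\Theta_L)=0$. With $V_0=L+L'$ for $L\neq L'$, applied to the intersection of two components, it gives $q(\Theta_L,\Theta_{L'})=0$.

Since $V$ is primitive, $q(I+\Omega_\alpha,I+\Omega_\alpha)>0$. By Lemma~\ref{lem:hodge}, $q(\Theta_L,\Theta_L)\leq0$ for each $L$. The sum of these numbers is $q(\Theta,\Theta)$, which is nonnegative by~\eqref{eq:movable}. So they all vanish, and $\Theta\in\rad q$. In particular $\Theta I^{\nu-1}H^{n-\nu}=0$.

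Now suppose that $\Theta I^jH^{n-j-1}=0$ for some $j$ with $1\leq j\leq\nu-1$. For the form $x\,y\,I^{j-1}H^{n-j-1}$, the class $I$ has positive square and is orthogonal to $\Theta$. By~\eqref{eq:movable} and Lemma~\ref{lem:hodge}, $\Theta$ lies in the radical. Hence $\Theta I^{j-1}H^{n-j}=0$. By descending induction $\Theta H^{n-1}=0$, and so $\Theta=0$.
\end{proof}

\begin{lemma}
\label{lem:vertical}
Let $f\colon X\to Y$ be a fibration with $d=\dim Y<n$. Let $I\neq0$ be a nef effective divisor that does not dominate $Y$. Then $I$ meets every prime divisor $\Delta$ that dominates $Y$.
\end{lemma}

\begin{proof}
Let $A$ be the pullback of an ample divisor, and let $e=\dim f(\Supp I)\leq d-1$. For $q(x,y)=x\,y\,A^eH^{n-e-2}$ we have $q(I,A)=0$, $q(I,I)\geq0$ and $q(I,H)>0$. Part~1 of Lemma~\ref{lem:hodge} forces $q(A,A)=0$, so $e=d-1$. Part~2 then gives $I\in cA+\rad q$, with $c>0$. Thus $q(I,\Delta)=cA^d\Delta H^{n-d-1}>0$.
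\end{proof}

Let $\Delta$ be a divisor with defining section $s$. A function $\psi$ on $X\minus\Delta$ has \emph{logarithmic growth} if $\psi+C\log|s|^2$ is bounded above for some $C>0$, where $|s|$ is taken in a smooth metric.

\begin{theorem}
\label{thm:liouville}
Let $V$ be a resolved space of polar parts, and let $\nu=\nu(I_V)$. Let $\Delta$ be a reduced divisor, each of whose components is disjoint from $I_\alpha$ for some nonzero resolved $\alpha\in V$. Let $\psi\geq0$ be a plurisubharmonic function on $X\minus\Delta$ with logarithmic growth. Then, after pulling back by a generically finite surjection, there is a fibration $X\to Y$ with $\dim Y\leq\nu$ such that $\psi$ is constant on its very general fibers.
\end{theorem}

\begin{proof}
If $\nu=n$, take $Y=X$. Assume that $\nu<n$, and put $I=I_V$. The hypotheses persist under generically finite pullback.

Consider the fibrations $X'\to Y$, with $X'$ smooth and generically finite over $X$, whose general fiber $F$ satisfies
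\[
\dim Y+\nu(I|_F)\leq\nu .
\]
The map to a point is one of them. Choose one with $\dim Y$ maximal, replace $X$ by $X'$, and let $F$ be a very general fiber. The image $V_F$ of $V$ in the polar parts on $F$ is resolved, with divisor $I|_F$, and $\nu(I|_F)<\dim F$.

If $V_F\neq0$, then $V_F$ is primitive. Otherwise, Lemma~\ref{lem:dichotomy} would give a fibration of a blow-up of $F$. By Convention~\ref{conv} the same would hold for the geometric generic fiber. That fibration would be defined over a finite extension of $\CC(Y)$, and it would contradict the maximality of $\dim Y$.

The fiber $F$ meets only those components of $\Delta$ that dominate $Y$. If such a component is disjoint from $I_\alpha$, then $I_\alpha$ dominates $Y$ by Lemma~\ref{lem:vertical}, so $\alpha|_F\neq0$. Hence each component $\Delta_a$ of $\Delta\cap F$ avoids the poles of a nonzero element of $V_F$. If $V_F=0$, there are no such components. Then $\psi|_F$ is plurisubharmonic on a compact manifold, and so it is constant.

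Suppose that $V_F\neq0$, and let $z$ be a local equation of $\sum\Delta_a$ in $F$. For large $C$, the functions $\psi+C\log|z|^2$ extend plurisubharmonically. They are local potentials of a closed positive current in the class of $C\sum\Delta_a$. Write this current as $T+\sum b_a[\Delta_a]$, where $b_a$ is its generic Lelong number along $\Delta_a$ and $T$ is positive.

Since $\psi\geq0$, we have $b_a\leq C$, and $T$ has zero generic Lelong number along every prime divisor. The class of $T$ is that of $\Theta=\sum(C-b_a)\Delta_a$. By Proposition~\ref{prop:negative}, $\Theta=0$. Thus $T=0$ and $b_a=C$ for all $a$. So $\psi$ extends to a pluriharmonic function on $F$, which is constant.
\end{proof}

\section{Systems with simple Galois group}
\label{sec:simple}

We return to differential equations. Let $G$ be the differential Galois group of $M$, with identity component $G^\circ$ and Lie algebra $\fg$. After a finite extension of $K$ the group becomes $G^\circ$, and further finite extensions do not change it.

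\begin{definition}
The module $M$ is of \textbf{simple type} if $G^\circ$ acts irreducibly and $[\fg,\fg]$ is simple. Its \textbf{number of essential variables} $\ev(M)$ is the least transcendence degree of a subfield $k$ of a finite extension $K'$ of $K$ such that $K'\otimes\End M$ is the pullback of a differential module over $k$.
\end{definition}

In this section $M$ is of simple type, $G$ is connected, and $\End M$ is irregular. We use a model as in Proposition~\ref{prop:global} that is also good for $\End M$.

Let $R$ be the set of nonzero differences $\varphi_i-\varphi_j$, and let $V$ be its span. Since the model is good, each $\alpha\in R$ is resolved, and the $I_\alpha$ are totally ordered near each point. So $V$ is resolved, and
\[
I_V\asymp\Irr(\End M).
\]

Group the indices $i$ into classes $c$ according to the value of $\varphi_i$. There are at least two classes. Let $U\subset X\minus D$ be the Zariski open set where $\eta_i-\eta_j$ is nonzero whenever $i$ and $j$ lie in different classes. On $U$, let $\pi_c$ be the projection of $E$ onto the sum of the generalized eigenspaces of $\theta$ that belong to $c$. Using the Hilbert--Schmidt norm, put
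\[
\psi=\log\sum_c|\pi_c|_h^2\;\geq\;0 .
\]

\begin{lemma}
\label{lem:psh}
The function $\psi$ is plurisubharmonic. If it is constant on a submanifold of $U$, then every $\pi_c$ is a horizontal endomorphism of $M$ on that submanifold.
\end{lemma}

\begin{proof}
The tuple $s=(\pi_c)$ is a holomorphic section of a direct sum of copies of the harmonic bundle $\End E$, and it is killed by the Higgs field. On a disc with coordinate $t$, write that Higgs field as $\vartheta\,dt$. The curvature is $-[\vartheta,\vartheta^\dagger]$, so
\[
\del_t\del_{\bar t}|s|^2=|\del_ts|^2+|\vartheta^\dagger s|^2 .
\]
By the Cauchy--Schwarz inequality, $\log|s|^2$ is subharmonic. If $|s|$ is constant, then $s$ is killed by each of $\bar\del$, $\del$, $\theta$ and $\theta^\dagger$, and so it is horizontal.
\end{proof}

Let $\Delta$ be the union of the prime divisors in $X\minus U$ that are disjoint from $I_\alpha$ for some $\alpha\in R$.

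\begin{lemma}
\label{lem:growth}
The function $\psi$ extends to a plurisubharmonic function on $X\minus\Delta$ with logarithmic growth.
\end{lemma}

\begin{proof}
Let $Z$ be a prime divisor in $X\minus U$, let $P$ be a general point of $Z$, and let $z$ be a local equation of $Z$. Use the decomposition $E=\bigoplus E_a$ at $P$; if $P\notin D$, it has a single summand.

Suppose that $i$ and $j$ belong to the same summand and to different classes. Then $\eta_i-\eta_j$ is a holomorphic section of $\Omega^1(\log D)$ near $P$. Let $k_{ij}$ be its order of vanishing along $Z$. As $P$ is general, there is a logarithmic vector field $\xi$ such that each $(\eta_i-\eta_j)(\xi)$ is $z^{k_{ij}}$ times a unit.

The endomorphism $u_a=(\theta_a-\frac12da)(\xi)$ has holomorphic eigenvalues. By interpolation, $\pi_c$ is a polynomial in $u_a$, composed with the projection onto the summand $E_a$ that contains $c$. The coefficients of this polynomial are holomorphic functions divided by products of the $(\eta_i-\eta_j)(\xi)$. By part~2 of Theorem~\ref{thm:mochizuki}, $\psi=O(\log|z|^{-1})$ near $P$, and $\psi$ is bounded if all the $k_{ij}$ vanish.

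Now suppose that $Z\not\subset\Delta$, and let $\alpha=\varphi_i-\varphi_j$ with $i$ and $j$ as above. Then $Z$ meets $I_\alpha$ at a point $Q$, but it is not contained in $I_\alpha$. Near $Q$, write $\alpha=y^{-m}v$, where the $y_l$ are equations of $D$ and $v$ is a unit. The form $\eta_i-\eta_j-\frac12d\alpha$ is logarithmic. So $y^m(\eta_i-\eta_j)$ is a section of $\Omega^1(\log D)$ in which $dy_l/y_l$ has coefficient $-\frac12m_lv(Q)$ at $Q$. This section is nowhere zero near $Q$, and $y^m$ is a unit at the general point of $Z$. Hence $k_{ij}=0$.

Thus, for large $C$, the function $\psi+C\log|s|^2$ is locally bounded above outside an algebraic set of codimension two, where $s$ defines $\Delta$. The lemma follows from the extension theorems for plurisubharmonic functions.
\end{proof}

\begin{lemma}
\label{lem:descent}
Let $X\to Y$ be a fibration. Suppose that $M$ has a nonscalar rational horizontal endomorphism on the very general fiber. Then $\End M$ is the pullback of a differential module over $\CC(Y)$.
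\end{lemma}

\begin{proof}
Write $K=\CC(X)$ and $k=\CC(Y)$. Since $k$ is algebraically closed in $K$, it is the field of constants of $\operatorname{Der}(K/k)$. Let $B\subset\End M$ be the $k$-space of elements killed by $\operatorname{Der}(K/k)$. By Convention~\ref{conv} and Galois descent, $\dim_kB>1$.

Lifts of derivations of $k$ preserve $B$. So $B$ is a differential module over $k$, and $K\otimes_kB$ is a submodule of $\End M$ of rank greater than one. By Schur's lemma, $G$ acts nontrivially on the corresponding representation. The group $G$ acts on $\End M$ through a simple adjoint group, which therefore acts faithfully on this subrepresentation.

Consequently, $\End M$ is a subquotient of a direct sum of tensor constructions on $K\otimes_kB$. Finally, every submodule of a pullback $K\otimes_kN$ is a pullback, since a $K$-subspace that is stable under $\operatorname{Der}(K/k)$ is defined over $k$.
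\end{proof}

\begin{theorem}
\label{thm:simple}
Let $M$ be of simple type, with $\End M$ irregular. Then
\[
\ev(M)=\kappa(\End M)=\nu(\End M)=1+\dim\lambda(\Supp I_V),
\]
where $\lambda$ is given by the leading terms of the differences of the exponential factors. More precisely, after a finite extension, $\End M$ is the pullback of a module $N$ on a variety of this dimension, and $\Irr(N)$ is nef and big.
\end{theorem}

\begin{proof}
Put $\nu=\nu(\End M)=\nu(I_V)$. The last equality is part~2 of Lemma~\ref{lem:polar}.

We claim that $\ev(M)\leq\nu$. This is clear if $\nu=n$. Otherwise, apply Theorem~\ref{thm:liouville} to $\psi$, using Lemmas~\ref{lem:psh} and~\ref{lem:growth}. We obtain a fibration $X\to Y$ with $\dim Y\leq\nu$, such that the $\pi_c$ are horizontal and bounded on the very general fiber $F$. By part~3 of Theorem~\ref{thm:mochizuki}, their entries in a rational frame have polynomial growth on $F$, so they are rational. The $\pi_c$ are not scalar, and Lemma~\ref{lem:descent} proves the claim.

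Now suppose that $\End M$ is the pullback of a module $N$ on a variety $Y$ of dimension $\ev(M)$. On suitable good models, $\Irr(\End M)$ is the pullback of $\Irr(N)$. Therefore
\[
\nu=\nu(N)\leq\dim Y=\ev(M)\leq\nu .
\]
So the nef divisor $\Irr(N)$ has positive top self-intersection, and it is big. Hence $\kappa(\End M)=\dim Y$.
\end{proof}

\begin{example}
\label{ex:pearcey}
The integrals $\int\exp(t^4+xt^2+yt)\,dt$ solve the irregular $A$-hyper\-geo\-metric system with $A=(1\ 2\ 4)$ and $\beta=-1$, restricted to the plane where the third variable equals~$1$. They generate a module $M$ of rank three. On the line $x=0$ they satisfy $4w'''+yw=0$, whose Galois group is $SL_3$~\cite{Kz}. So $M$ is of simple type.

The exponential factors are the critical values of $t^4+xt^2+yt$. The ratios of their differences are nonconstant algebraic functions of $y^2/x^3$. Thus $\ev(M)=2$, and $\Irr(\End M)$ is big.
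\end{example}

\section{Abundance of the irregularity divisor}
\label{sec:abundance}

The general case reduces to the simple factors and the characters of the Galois group, by the following comparison.

\begin{lemma}
\label{lem:compare}
Let $M$ be semisimple, with connected Galois group $G$. Let $M'$ be the module attached to a representation of $G$ with finite kernel. Then $\Irr(M)\asymp\Irr(M')$ on a common unramified good model.
\end{lemma}

\begin{proof}
It is enough to compare the largest pole orders of the irregular values along each prime divisor. This order does not increase under direct sums, tensor products, duals and subquotients. So the order for $M'$ is at most the order for $M$.

The kernel is central. Let $e$ be its cardinality, and let $M_1$ be an irreducible summand of $M$. The kernel acts trivially on $M_1^{\otimes e}$, which therefore belongs to the tensor category generated by $M'$. The irregular values of $M_1^{\otimes e}$ include $e$ times those of $M_1$. This gives the reverse inequality.
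\end{proof}

\begin{theorem}
\label{thm:abundance}
Let $M$ be a differential module over $K$, with Galois group $G$. Assume one of the following conditions.
\begin{enumerate}[a)]
\item The Lie algebra of $G$ is perfect.
\item We have $K=\CC(x_1,\dots,x_n)$, and $G$ is connected or $G^\circ$ acts irreducibly.
\end{enumerate}
Then $\kappa(M)=\nu(M)$. More precisely, there are a good model $X$ over a finite extension of $K$, a fibration $f\colon X\to Y$ with $\dim Y=\nu(M)$, and a nef, big and effective divisor $J$ on $Y$, such that
\[
\Irr(M)\asymp f^*J .
\]
\end{theorem}

\begin{proof}
If $M$ is regular, take $Y$ to be a point and $J=0$. Otherwise, replace $M$ by its semisimplification. This replaces $G$ by its reductive quotient and preserves the hypotheses.

In case~(a), the center of $G^\circ$ is finite. In case~(b), there are characters $\chi_l$ of $G$ whose common kernel meets the center of $G^\circ$ in a finite group. Indeed, we may take generators of the character group if $G$ is connected, and the determinant if $G^\circ$ acts irreducibly.

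Each $\chi_l$ gives a module $L_l$ of rank one over $\CC(x)$. The irregular value of $L_l$ is a polar part on a good model of $\CC(x)$. Since $H^1(\cO)=0$ on such a model, it is the polar part of a rational function $g_l$. So $\Irr(L_l)=g_l^*(\infty)$ once $g_l$ is a morphism to $\PP^1$. We discard the $L_l$ that are regular.

Now extend $K$ so that $G$ is connected. Let $M_j$ be the module attached to the $j$-th simple ideal of $\fg$; it is of simple type. By Lemma~\ref{lem:compare},
\[
\Irr(M)\asymp\sum_j\Irr(M_j)+\sum_l\Irr(L_l)\asymp\sum_j\Irr(\End M_j)+\sum_l\Irr(L_l).
\]
By Theorem~\ref{thm:simple} and the previous paragraph, on a suitable model each nonzero term on the right has the form $f_i^*J_i$. Here $f_i\colon X\to Y_i$ is surjective, and $J_i$ is nef, big and effective.

Let $Y$ be a resolution of the Stein factorization of $(f_i)\colon X\to\prod Y_i$, and blow up $X$ so that it maps to $Y$. Let $J$ be the sum of the pullbacks of the $J_i$ to $Y$. Each $J_i$ is $\mathbb Q$-linearly equivalent to an ample divisor plus an effective one. The variety $Y$ dominates each $Y_i$ and is generically finite over its image in the product. So $J$ is big. Therefore both $\kappa(M)$ and $\nu(M)$ equal $\dim Y$.
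\end{proof}

For a curve $C\subset X$ not contained in $D$, let $\irr(M|_C)$ be the sum of the irregularities of $M$ at all points of the normalization of $C$.

\begin{corollary}
\label{cor:height}
In the situation of Theorem~\ref{thm:abundance}, the restriction of $M$ to a general fiber of $f$ is regular, so its solutions are of Nilsson class. Let $A$ be ample on $Y$. There are a constant $c>0$ and a proper closed subset $\Sigma\subset X$ such that
\[
c^{-1}\,(A\cdot f_*C)\;\leq\;\irr(M|_C)\;\leq\;c\,(A\cdot f_*C)
\]
for every irreducible curve $C\not\subset\Sigma$. In particular, $M$ is regular on such a curve if and only if the curve lies in a fiber of $f$.
\end{corollary}

\begin{proof}
A general fiber misses $f^*J$, so the irregular values of $M$ on it are zero. Irregular values pull back to curves, and hence $\irr(M|_C)=\Irr(M)\cdot C$ for $C\not\subset D$. Write $J\sim_{\mathbb Q}\varepsilon A+B$, with $\varepsilon>0$ and $B$ effective, and take $\Sigma=D\cup f^{-1}(\Supp B)$. This gives the lower bound. The upper bound holds because $mA-J$ is ample for large $m$.
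\end{proof}

Some hypothesis is needed in Theorem~\ref{thm:abundance}, as the following form of an example of Serre shows (see~\cite[Chapter~VI]{Ha}).

\begin{example}
\label{ex:serre}
Let $S$ be the nontrivial extension of an elliptic curve by $\mathbb G_a$. Compactify it to a ruled surface $X$ by adding a section $I$. Then $I^2=0$, and $S$ has no nonconstant regular functions.

Let $\eta$ be an invariant one-form on $S$ that is nonzero on $\mathbb G_a$. It is closed and has a double pole along $I$. The module $M=(\CC(X),d+\eta)$ has $\Irr(M)=I$. Hence $\nu(M)=1$ and $\kappa(M)=0$.
\end{example}

\section{Formal solutions along the irregularity divisor}
\label{sec:formal}

In this last section we show that formal solutions along the whole irregularity divisor converge as soon as its numerical dimension is at least two. The argument follows the theory of formal functions of Hironaka and Matsumura~\cite{HM}; see also~\cite[Chapter~V]{Ha}. What Theorem~\ref{thm:simple} adds is that the numerical hypothesis holds for all irregular systems of simple type that do not come from curves.

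Let $Z\subset X$ be a divisor, and let $\widehat X$ be the formal completion of $X$ along $Z$. Put
\[
\widehat K=\bigcup_{B\geq0}H^0(\widehat X,\cO(B)),
\]
where $B$ runs through the effective divisors on $X$. This ring contains $\CC(X)$. A \emph{formal solution along $Z$} of a differential module is a horizontal vector with entries in $\widehat K$, with respect to a rational basis. Formal homomorphisms and isomorphisms along $Z$ are defined in the same way.

\begin{proposition}
\label{prop:G3}
Let $I=\sum i_aZ_a$ be a nef effective divisor whose support $Z$ has simple normal crossings. If $\nu(I)\geq2$, then $Z$ is connected and $\widehat K=\CC(X)$.
\end{proposition}

\begin{proof}
Suppose that $I=I_1+I_2$ with disjoint supports. Both summands are nef. For the form $x\,y\,H^{n-2}$, one of them has positive square, so the other is zero by Lemma~\ref{lem:hodge}. Thus $Z$ is connected; this step does not use normal crossings. It follows that $\widehat K$ is a domain.

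Let $B$ be very ample. We claim that $h^0(\widehat X,\cO(mB))=O(m^n)$. A nonzero section has a finite order of vanishing $v_a$ along each $Z_a$. It induces a nonzero section of $mB-\sum_bv_bZ_b$ on each $Z_a$. Intersect with $B^{n-2}$, multiply by $i_a$, and add. We obtain
\[
\sum_bv_b\,(Z_b\,I\,B^{n-2})\leq m\,I\,B^{n-1}.
\]
The numbers $Z_bIB^{n-2}$ are nonnegative. One of them, say the one with $b=0$, is positive, because $\nu(I)\geq2$. Hence $v_0\leq Cm$. Filter the sections by $v_0$. There are $O(m)$ graded pieces, and the $j$-th one embeds in $H^0(Z_0,\cO(mB-jZ_0))$, which has dimension $O(m^{n-1})$. This proves the claim.

Let $u\in\widehat K$, and take $B$ very ample with $u\in H^0(\widehat X,\cO(B))$. If $u$ were transcendental over $\CC(X)$, the dimensions above would grow at least like $m^{n+1}$. So $u$ is algebraic. Let $\rho\colon X'\to X$ be the normalization of $X$ in $\CC(X)(u)$.

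Since $\widehat X$ is regular, the inclusion $\CC(X)(u)\subset\widehat K$ defines a morphism $\widehat X\to X'$ over $X$. If it sends $x\in Z$ to $x'$, it gives a surjection $\widehat\cO_{X',x'}\to\widehat\cO_{X,x}$ between domains of the same dimension. Thus $\rho$ is \'etale at $x'$. The image of $Z$ is therefore open and closed in $\rho^{-1}(Z)$.

The set $\rho^{-1}(Z)$ is connected, by the first paragraph applied to a resolution of $X'$. So $\rho^{-1}(x)$ is the single reduced point $x'$. Hence $\rho$ has degree one, and $u\in\CC(X)$.
\end{proof}

\begin{corollary}
\label{cor:formal}
Let $M$ be of simple type, with $\End M$ irregular. Assume that $\End M$ does not become a pullback from a curve over any finite extension of $K$. Let $X$ be a good model for $\End M$ with $\CC(X)=K$, and let $Z=\Supp\Irr(\End M)$. Then the following hold.
\begin{enumerate}[1.]
\item The divisor $Z$ is connected.
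\item Every formal solution along $Z$, of any differential module over $K$, is rational.
\item Every differential module that is formally isomorphic to $M$ along $Z$ is isomorphic to $M$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:simple}, $\nu(\End M)=\ev(M)\geq2$. Apply Proposition~\ref{prop:G3} to the entries of a formal solution, and to those of a formal isomorphism and its inverse.
\end{proof}

\begin{remark}
The corollary applies to the system in Example~\ref{ex:pearcey}. The exclusion of curves is necessary. The equations $w''=(z^3+c)w$ are formally isomorphic at infinity for all $c\in\CC$, but their Stokes multipliers depend on $c$~\cite{Sib}.

It is also essential that the formal objects are defined along all of $Z$. A Nilsson series solution at a single boundary point can diverge, as the examples in~\cite[Section~6]{DMM} show.
\end{remark}

\begin{thebibliography}{DMM}

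\bibitem[Bo]{Bo} S. Boucksom, \emph{Divisorial Zariski decompositions on compact complex manifolds}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{37} (2004), 45--76.

\bibitem[BH]{BH} P. Br\"and\'en and J. Huh, \emph{Lorentzian polynomials}, Ann. of Math. (2) \textbf{192} (2020), 821--891.

\bibitem[DMM]{DMM} A. Dickenstein, F. N. Mart\'{\i}nez and L. F. Matusevich, \emph{Nilsson solutions for irregular $A$-hypergeometric systems}, Rev. Mat. Iberoam. \textbf{28} (2012), 723--758.

\bibitem[Ey]{Ey} P. Eyssidieux, \emph{Sur la convexit\'e holomorphe des rev\^etements lin\'eaires r\'eductifs d'une vari\'et\'e projective alg\'ebrique complexe}, Invent. Math. \textbf{156} (2004), 503--564.

\bibitem[Ha]{Ha} R. Hartshorne, \emph{Ample subvarieties of algebraic varieties}, Lecture Notes in Math. 156, Springer, 1970.

\bibitem[HM]{HM} H. Hironaka and H. Matsumura, \emph{Formal functions and formal embeddings}, J. Math. Soc. Japan \textbf{20} (1968), 52--82.

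\bibitem[HT]{HT} H. Hu and J.-B. Teyssier, \emph{Cohomological boundedness for flat bundles on surfaces and applications}, arXiv:2204.14230.

\bibitem[Kz]{Kz} N. M. Katz, \emph{On the calculation of some differential Galois groups}, Invent. Math. \textbf{87} (1987), 13--61.

\bibitem[Kt]{Kt} L. Katzarkov, \emph{On the Shafarevich maps}, in: Algebraic geometry, Santa Cruz 1995, Proc. Sympos. Pure Math. 62, Part 2, Amer. Math. Soc., 1997, 173--216.

\bibitem[Ke2]{Ke2} K. S. Kedlaya, \emph{Good formal structures for flat meromorphic connections, II: Excellent schemes}, J. Amer. Math. Soc. \textbf{24} (2011), 183--229.

\bibitem[Ke3]{Ke3} K. S. Kedlaya, \emph{Good formal structures for flat meromorphic connections, III: Irregularity and turning loci}, arXiv:1308.5259.

\bibitem[Kr]{Kr} I. M. Krichever, \emph{Methods of algebraic geometry in the theory of non-linear equations}, Russian Math. Surveys \textbf{32} (1977), no.~6, 185--213.

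\bibitem[LPT]{LPT} F. Loray, J. V. Pereira and F. Touzet, \emph{Representations of quasiprojective groups, flat connections and transversely projective foliations}, J. \'Ec. polytech. Math. \textbf{3} (2016), 263--308.

\bibitem[Mo]{Mo} T. Mochizuki, \emph{Wild harmonic bundles and wild pure twistor $D$-modules}, Ast\'erisque \textbf{340} (2011).

\bibitem[Mo2]{Mo2} T. Mochizuki, \emph{Algebraic integrable connections with bounded irregularity}, arXiv:2603.02750.

\bibitem[Na]{Na} A. Nakayashiki, \emph{Structure of Baker--Akhiezer modules of principally polarized abelian varieties, commuting partial differential operators and associated integrable systems}, Duke Math. J. \textbf{62} (1991), 315--358.

\bibitem[Ne]{Ne} A. Neeman, \emph{Ueda theory: theorems and problems}, Mem. Amer. Math. Soc. \textbf{81} (1989), no.~415.

\bibitem[SST]{SST} M. Saito, B. Sturmfels and N. Takayama, \emph{Gr\"obner deformations of hypergeometric differential equations}, Springer, 2000.

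\bibitem[Sib]{Sib} Y. Sibuya, \emph{Global theory of a second order linear ordinary differential equation with a polynomial coefficient}, North-Holland, 1975.

\bibitem[Si1]{Si1} C. Simpson, \emph{Higgs bundles and local systems}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{75} (1992), 5--95.

\bibitem[Si2]{Si2} C. Simpson, \emph{Lefschetz theorems for the integral leaves of a holomorphic one-form}, Compositio Math. \textbf{87} (1993), 99--113.

\bibitem[Te]{Te} J.-B. Teyssier, \emph{Moduli of Stokes torsors and singularities of differential equations}, arXiv:1802.00289.

\bibitem[Zu]{Zu} K. Zuo, \emph{Kodaira dimension and Chern hyperbolicity of the Shafarevich maps for representations of $\pi_1$ of compact K\"ahler manifolds}, J. Reine Angew. Math. \textbf{472} (1996), 139--156.

\end{thebibliography}

\end{document}
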